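\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\OWh}{OWh}
\DeclareMathOperator{\FR}{FR}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\low}{low}
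\DeclareMathOperator{\val}{val}

\begin{document}

\title[$\ell^2$-Betti numbers of automorphism groups of free products]
{The $\ell^2$-Betti numbers of the automorphism\\ group of a free product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the poset of free factor systems of a free product has
homology in a single degree, and deduce a vanishing theorem for the
$\ell^2$-Betti numbers of automorphism groups of free products. If $G$
is a free product of finite groups, or a free group, then the
$\ell^2$-Betti numbers of $\Aut(G)$ and $\Out(G)$ vanish except in the
virtual cohomological dimension. The same holds for homology growth over
any field. This refines the Euler characteristic formulas of Jensen,
McCammond and Meier, and answers questions of Gaboriau--Guerch--Horbez
and Gaboriau--No\^us.
\end{abstract}

\maketitle

\section{Introduction}

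Let $G=G_1\ast\cdots\ast G_n\ast F_k$, where the $G_i$ are non-trivial
finitely generated groups, $F_k$ is free of rank $k$, and $n+k\ge2$.
For $k=0$, Jensen, McCammond and Meier \cite{JMM07} studied the Euler
characteristic of the Whitehead automorphism group of $G$. An Euler
characteristic is an alternating sum of $\ell^2$-Betti numbers $\bt_j$,
and this article concerns the individual terms of that sum. The groups
in our main result are described in Definition~\ref{def:groups}; for
$k=0$ they are $\OWh(G)$ and $\Wh(G)$.

\begin{mainthm}\label{A}
Put $d=n-2$ if $k=0$, and $d=2k+n-3$ if $k\ge1$. Then
\[
\bt_j(\Out(G,\cF))=0 \text{ for } j<d,\qquad
\bt_j(\Aut(G,\cF))=0 \text{ for } j<d+1 .
\]
If the given decomposition is a Grushko decomposition, the same holds
for $\Out(G)$ and $\Aut(G)$.
\end{mainthm}

In the two classical cases, $d$ is the virtual cohomological dimension
of $\Out(G)$, so Theorem~\ref{A} determines every $\ell^2$-Betti number.

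\begin{mainthm}\label{B}
Let $G=G_1\ast\cdots\ast G_n$ be a free product of $n\ge2$ non-trivial
finite groups. Put $\beta=-\chi(G)=n-1-\sum_i|G_i|^{-1}$, and let
$\Omega$ be the group of permutations of the indices that preserve the
isomorphism types of the $G_i$. Then
\begin{align*}
\bt_{n-2}(\OWh(G))&=\frac{\beta^{n-2}}{\prod_i|\Inn(G_i)|}, &
\bt_{n-1}(\Wh(G))&=\frac{\beta^{n-1}}{\prod_i|\Inn(G_i)|},\\
\bt_{n-2}(\Out(G))&=\frac{\beta^{n-2}}{|\Omega|\prod_i|\Aut(G_i)|}, &
\bt_{n-1}(\Aut(G))&=\frac{\beta^{n-1}}{|\Omega|\prod_i|\Aut(G_i)|},
\end{align*}
and $\bt_{n-1}(\FR(G))=\beta^{n-1}$, with the convention $0^0=1$. All
other $\ell^2$-Betti numbers of these five groups are zero.
\end{mainthm}

For abelian factors, alternating sums give back the formulas of
\cite{JMM07}. For non-abelian factors those formulas need a correction,
which is explained in Remark~\ref{rem:correction}.

\begin{mainthm}\label{C}
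Let $k\ge2$. Then $\bt_j(\Out(F_k))=0$ for $j\ne2k-3$, and
$\bt_j(\Aut(F_k))=0$ for $j\ne 2k-2$. The remaining values are
\[
\bt_{2k-3}(\Out(F_k))=-\chi(\Out(F_k)),\qquad
\bt_{2k-2}(\Aut(F_k))=(1-k)\,\chi(\Out(F_k)).
\]
\end{mainthm}

Concentration in the top degree was proved by McCammond and Meier
\cite{MM04} for the Whitehead groups of $\Z\ast\cdots\ast\Z$. For the
free product $W_n$ of $n$ groups of order two, Gaboriau, Guerch and
Horbez proved that $\bt_j(\Out(W_n))=0$ for $j\le\lfloor n/2\rfloor-1$,
and asked whether vanishing persists up to $j=n-3$
\cite[Question~4]{GGH22}. Theorem~\ref{B} shows that it does.
Gaboriau and No\^us proved that $\bt_{2k-3}(\Out(F_k))>0$ and asked
whether all the other $\ell^2$-Betti numbers vanish
\cite[Question~1.2]{GN19}. Theorem~\ref{C} answers this question. As they
anticipated, the two results together give another proof of the theorem
of Borinsky and Vogtmann that $\chi(\Out(F_k))<0$ \cite{BV20}.

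\begin{defn}[The automorphism groups]\label{def:groups}
Write $\cF=\{[G_1],\dots,[G_n]\}$ for the set of conjugacy classes of the
factors. The group $\Aut(G,\cF)$ consists of the automorphisms whose
restriction to each $G_i$ is conjugation by an element of $G$, and
$\Out(G,\cF)$ is its image in $\Out(G)$. For $n=0$ these are $\Aut(F_k)$
and $\Out(F_k)$. For $k=0$ they are the \emph{Whitehead groups} $\Wh(G)$
and $\OWh(G)$, and the \emph{Fouxe-Rabinovitch group} $\FR(G)$ is the
kernel of the natural map $\Wh(G)\to\prod_i\Inn(G_i)$; see \cite{MM96}.
\end{defn}

The proofs rest on a connectivity theorem. Let $\cP(G,\cF)$ be the poset
of free factor systems strictly between $\cF$ and $\{[G]\}$.

\begin{mainthm}\label{D}
The reduced integral homology of $\cP(G,\cF)$ vanishes outside degree
$2k+n-3$. For $k\ge2$, the poset $\cP(F_k,\emptyset)$ is homotopy
equivalent to a wedge of $(2k-3)$-spheres.
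\end{mainthm}

Br\"uck and Gupta \cite{BG20} showed that $\cP(F_k,\emptyset)$ is
homotopy equivalent to the simplicial boundary of Outer space and is
$(k-2)$-connected; a relative version is in \cite{BP24}. Br\"uck
\cite{Bru26} recently gave evidence that this boundary is
$(2k-3)$-spherical, an analogue for $\Out(F_k)$ of Rognes's connectivity
conjecture. Theorem~\ref{D} confirms this.

Section~\ref{sec:trees} sets up free splittings with marked points,
which we call hairs. Section~\ref{sec:roots} contains the combinatorial
argument and the proof of Theorem~\ref{D}. In Section~\ref{sec:coeff} we
prove a vanishing result for the case in which one factor has an element
of infinite order. Section~\ref{sec:proofs} combines the two to prove
Theorems~\ref{A}--\ref{C}, and Section~\ref{sec:growth} treats homology
growth over an arbitrary field.

Several of the tools have precedents. The stalks and branches of
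Section~\ref{sec:roots} are adapted from work on Kontsevich's graph
complexes \cite{LV14,Wi15}; cut vertices are removed in a related way in
\cite{CGV05,Bru26}. Filtering by the valence of a base point is the idea
behind the degree theorem of Hatcher and Vogtmann \cite{HV98}. Deducing
vanishing from the stabilizers of an action on a highly connected complex
is the strategy of \cite{ABFG21,GGH22}.

\section{Trees and Hairs}\label{sec:trees}

For a bounded below complex $C$ of free abelian groups, let $\low(C)$ be
the least $j$ with $H_j(C)\ne0$, or $\infty$ if $C$ is acyclic. Let
$C[m]$ denote $C$ with degrees raised by $m$. By the K\"unneth theorem,
$\low(C\otimes C')\ge\low(C)+\low(C')$. If $C$ has a finite filtration,
then $\low(C)$ is at least the minimum of $\low$ over the successive
quotients. We also use Quillen's fibre lemma \cite[1.6]{Qu78}: an order
preserving or order reversing map of posets $f\colon P\to P'$ is a
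homotopy equivalence if every $f^{-1}(P'_{\ge p})$ is contractible.

\subsection{Splittings}

In Sections~\ref{sec:trees}--\ref{sec:coeff} we drop the assumption
$n+k\ge2$, since smaller groups occur in the inductions.

\begin{defn}[Free factor systems]
A \emph{free factor system} of a finitely generated group $G$ is a set
$\cF=\{[G_1],\dots,[G_n]\}$ of conjugacy classes of non-trivial subgroups
such that $G=G_1\ast\cdots\ast G_n\ast F_k$ for suitable representatives.
We allow $\cF=\emptyset$ and $\cF=\{[G]\}$. The number $k$ is determined
by $\cF$, and we put
\[
\delta(G,\cF)=2k+n .
\]
Thus $\delta(G,\cF)=1$ exactly when $\cF=\{[G]\}$. Write $\cF\le\cF'$ if
each member of $\cF$ is conjugate into a member of $\cF'$.
\end{defn}

Suppose $\cF\le\cF'$. By the Kurosh subgroup theorem (see
\cite[\S2]{HM14}), $\cF$ induces a free factor system $\cF|A$ on each
member $A$ of $\cF'$, and
\begin{gather}
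[\cF,\cF']\cong\prod_{[A]\in\cF'}\bigl[\cF|A,\{[A]\}\bigr],
\label{eq:interval}\\
\delta(G,\cF)-\delta(G,\cF')=\sum_{[A]\in\cF'}\bigl(\delta(A,\cF|A)-1\bigr).
\label{eq:delta}
\end{gather}
In particular $\delta$ is strictly decreasing on the poset of free factor
systems.

\begin{defn}[Types and splittings]
A \emph{type} is a triple $M=(G,\cF,s)$ with $s\ge0$, other than
$(1,\emptyset,s)$ with $s\le2$ and $(\Z,\emptyset,0)$. The elements of
the free $G$-set $G\times\{1,\dots,s\}$ are called \emph{hairs}.

A \emph{splitting} of $M$ is a simplicial tree $T$ on which $G$ acts
without inversions, with trivial edge stabilizers and finitely many edge
orbits, together with an equivariant map from the hairs to the vertices.
We picture a hair as a half-open edge attached at its image. We require
that each $G_i$ fix a vertex, and that each vertex with trivial
stabilizer meet at least three edges and hairs in total. Splittings are
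taken up to equivariant isomorphism respecting the hairs.

Let $e(T)$ be the number of edge orbits. The splitting with $e(T)=0$ is
\emph{trivial}. The non-trivial vertex stabilizers of $T$ form a free
factor system $\cF(T)\ge\cF$, and $T$ is \emph{Grushko} if $\cF(T)=\cF$.
Write $S\le T$ if $S$ is obtained from $T$ by collapsing some edge
orbits. Let $\cS(M)$ be the poset of all splittings, $\cS^\circ(M)$ the
subposet of non-trivial ones, and $\cO(M)$ the subposet of Grushko ones.
\end{defn}

Replacing each hair by an edge that ends at a vertex with stabilizer
$\Z/2$ turns a splitting of $M$ into an ordinary free splitting of
$G\ast\Z/2\ast\cdots\ast\Z/2$. So the standard facts about free
splittings \cite{GL07,HM14} hold with hairs. In particular, a splitting
has no non-trivial automorphisms, and $\cS^\circ(M)$ is the face poset of
a simplicial complex in which $T$ has dimension $e(T)-1$.

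Each vertex $v$ of a splitting has its own type
$M_v=(G_v,\cF|G_v,s_v)$, whose hairs are the edges and hairs meeting $v$.
Thus $s_v$ is the valence of $v$ in the quotient graph, with hairs
counted. We use the same letter for a vertex and its image in the
quotient graph. Put $\mu(M)=3k+2n+s-3$, and note that $\mu(M)\ge0$ when
$s\ge1$. Collapsing a loop at $v$ produces a vertex with
$\mu=\mu(M_v)+1$. Collapsing an edge between distinct vertices $u,v$ of
the quotient graph produces a vertex with $\mu=\mu(M_u)+\mu(M_v)+1$. It
follows that $e(T)\le\mu(M)$ for every non-trivial $T$, so all the
filtrations below are finite.

\begin{defn}[The group of a type]
Consider pairs $(\varphi,f)$, where $\varphi\in\Aut(G,\cF)$ and $f$ is a
permutation of the hairs of the form $f(g,i)=(\varphi(g)g_i,i)$ with
$g_1,\dots,g_s\in G$. Each $g\in G$ gives such a pair, namely conjugation
and left multiplication by $g$. The quotient of the group of all pairs
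by the pairs coming from $G$ is denoted $\Gamma(M)$. It acts on $\cS(M)$.
We have
\[
\Gamma(G,\cF,0)=\Out(G,\cF),\qquad
\Gamma(G,\cF,s)\cong G^{s-1}\rtimes\Aut(G,\cF)\quad(s\ge1).
\]
\end{defn}

For each $i$, an element of $\Gamma(M)$ has a unique representative
$(\varphi_i,f_i)$ that fixes the hair $(1,i)$. If $G$ has trivial center
and $s\ge1$, this identifies $\Gamma(M)$ with
\begin{equation}\label{eq:tuples}
\{(\varphi_1,\dots,\varphi_s)\in\Aut(G,\cF)^s :
\text{all $\varphi_i$ have the same image in $\Out(G)$}\}.
\end{equation}

\begin{lem}[Working vertex by vertex]\label{lem:local}
Let $S$ be a splitting of $M$, and let $v$ range over the vertices of
$G\backslash S$.
\begin{enumerate}
\item The poset of splittings $T\ge S$ is $\prod_v\cS(M_v)$. The edge
orbits of $T=(T_v)$ are those of $S$ together with those of the $T_v$,
and $T$ is Grushko if and only if every $T_v$ is.
\item The elements of $\Gamma(M)$ that fix $S$ and act trivially on
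$G\backslash S$ form the group $\prod_v\Gamma(M_v)$, which acts on the
product in (1) factor by factor. To find the component at $v$, choose a
representative fixing $v$, and restrict it to $G_v$ and to the edges and
hairs at $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the usual blow-up: replace $v$ by $T_v$ and reattach the
edges and hairs at $v$ as the hairs of $T_v$ prescribe. Part (2) is
Levitt's description of the stabilizer of a free splitting
(\cite[\S4]{Le05}, \cite[\S5]{GL07}). It says that the outer
automorphisms fixing a non-trivial free splitting and acting trivially on
its quotient graph form the group $\prod_v G_v^{s_v-1}\rtimes\Aut(G_v)$.
Since $G_v$ is malnormal, such an automorphism acts on $G_i\le G_v$ by a
conjugation exactly when its component at $v$ does. Hairs are handled by
the replacement above, and the added vertices contribute trivial factors.
\end{proof}

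\subsection{Adding a hair}

Let $M=(G,\cF,s)$ be a type and $M^+=(G,\cF,s+1)$. A \emph{cell} of a
splitting $T$ of $M$ is a single vertex, edge or hair of $T$ (not an
orbit). Given a cell $c$, attach the hair $(1,s+1)$ at $c$ if $c$ is a
vertex, and at a new vertex in the interior of $c$ otherwise, and extend
equivariantly. When $c$ is a hair, its initial segment becomes a new
edge. This construction is undone by deleting the last orbit of hairs and
erasing any vertices of valence two with trivial stabilizer. The triples
excluded in the definition of a type are those for which the erasing
could fail.

So the splittings of $M^+$ are the pairs $(T,c)$, and $(T,c)$ is Grushko
exactly when $T$ is. Moreover $(T,c)\le(T',c')$ if and only if $T\le T'$
and $c$ is equal to, or is an endpoint of, the image of $c'$ in $T$.

The geometric input we need is the contractibility of Outer space:
\emph{if $n+k\ge2$, then $\cO(G,\cF,0)$ is contractible.} This is due to
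Culler and Vogtmann \cite{CV86} for $n=0$, and to Guirardel and Levitt
\cite[\S4]{GL07} for $n\ge1$. For free groups, the second assertion below
is due to Hatcher \cite{Ha95} and to Br\"uck and Gupta \cite{BG20}.

\begin{prop}\label{prop:contractible}
For every type $M$ the poset $\cO(M)$ is contractible. If $G\ne1$ and
$\cF\ne\{[G]\}$, then $\cS^\circ(M)$ is contractible as well.
\end{prop}

\begin{proof}
Consider the forgetful map $\cO(M^+)\to\cO(M)$. The preimage of
$\cO(M)_{\ge T}$ deformation retracts to the preimage of $T$, by the
order preserving map $(T',c')\mapsto(T,\text{image of }c')$, which lies
below the identity. The preimage of $T$ is the poset of cells of a tree
with hairs, and is contractible. So the forgetful map is a homotopy
equivalence. It remains to consider the least $s$ allowed for $(G,\cF)$.
If $n+k\ge2$ we use the contractibility of Outer space. The other cases
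are $(1,\emptyset,3)$, $(\Z,\emptyset,1)$ and $(G,\{[G]\},0)$, and there
$\cO(M)$ is a point.

Under the additional hypotheses $\cO(M)\subset\cS^\circ(M)$. For
$S\in\cS^\circ(M)$, the Grushko splittings $T\ge S$ form the contractible
poset $\prod_v\cO(M_v)$, so the inclusion is a homotopy equivalence.
\end{proof}

\begin{defn}[Two chain complexes]
Let $C(M)$ have one generator of degree $e(T)$ for each splitting $T$,
oriented by an ordering of its edge orbits. The differential is the
alternating sum of the collapses of single orbits. The non-Grushko
splittings span a subcomplex, and we write $K(M)$ for the quotient.
\end{defn}

The complex $C(M)$ is the augmented chain complex of $\cS^\circ(M)$,
raised by one degree. If $G=1$ or $\cF=\{[G]\}$, every splitting is
Grushko and $C(M)=K(M)$. In all other cases $C(M)$ is acyclic, by
Proposition~\ref{prop:contractible}.

\begin{lem}[The effect of a hair]\label{lem:hair}
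Let $M=(G,\cF,s)$ be a type, and let $\simeq$ denote quasi-isomorphism.
\begin{enumerate}
\item If $s=0$, then $K(M^+)\simeq K(M)$.
\item If $s\ge1$, then $K(M^+)\simeq K(M)\otimes J[1]$ for a free abelian
group $J$.
\item Suppose $s=0$, $n\ge1$ and $\cF\ne\{[G]\}$. Let $Q$ be the quotient
of $K(M^+)$ by the splittings whose hairs are attached at vertices with
non-trivial stabilizer. Then $Q\simeq K(M)\otimes J'[1]$ for a non-zero
free abelian group $J'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_*(T)$ be the chain complex with the vertices of $T$ in degree $0$
and the edges and hairs in degree $1$. The boundary of a hair is the
vertex at which it is attached. By the description of the splittings of
$M^+$,
\[
K(M^+)=\bigoplus_{T\in\cO(M)}C_*(T)[e(T)].
\]
The differential is the signed sum of the differentials of the $C_*(T)$
and of the chain maps $C_*(T)\to C_*(T')$ induced by collapses $T\to T'$
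of one orbit with $T'$ Grushko. Filtering by $e(T)$ shows that we may
replace the $C_*(T)$ by quasi-isomorphic complexes, provided we do so
compatibly with collapses.

If $s=0$, use the augmentations $C_*(T)\to\Z$. If $s\ge1$, then
$H_0(C_*(T))=0$. Since $T$ is a tree, recording the coefficients of the
hairs identifies the $1$-cycles with
$J=\ker(\Z[G\times\{1,\dots,s\}]\to\Z)$, compatibly with collapses.

For (3), the vertices with non-trivial stabilizer of any Grushko
splitting are canonically identified with the set $Y=\coprod_iG/G_i$.
The complex $Q$ is obtained by using $C_*(T,Y)$ in place of $C_*(T)$.
Its homology is $J'=\ker(\Z[Y]\to\Z)$, in degree $1$. Finally $J'\ne0$,
because $Y$ has at least two elements.
\end{proof}

\section{Roots and Free Factor Systems}\label{sec:roots}

The goal of this section is the following estimate, from which
Theorem~\ref{D} follows quickly.

\begin{thm}\label{thm:K}
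Let $M=(G,\cF,s)$ be a type and $\delta=\delta(G,\cF)$. Then
\[
\low K(M)\ge
\begin{cases}
s-3&\text{if }G=1,\\
\delta-1&\text{if }G\ne1\text{ and }s=0,\\
\delta+s-2&\text{if }G\ne1\text{ and }s\ge1.
\end{cases}
\]
\end{thm}

The complex $K(1,\emptyset,3)$ is $\Z$ in degree $0$, so the first case
follows from Lemma~\ref{lem:hair}(2). By the same lemma, the other two
cases follow from the case $s=1$. We prove that case by cutting the
quotient graph at the vertex carrying the hair. Removing this vertex
lowers the rank but creates new hairs, and Lemma~\ref{lem:hair} shows
that they make up for the loss.

\subsection{Rooted trees}

\begin{defn}[Roots, stalks and branches]
Let $G\ne1$. A \emph{rooted tree} for $(G,\cF)$ is a $G$-tree with a
chosen vertex, the \emph{root}, that has trivial stabilizer and positive
valence. The tree must satisfy the conditions for a Grushko splitting
without hairs, except that the valence condition is waived on the orbit
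of the root. If the root has valence one, its edge is called a
\emph{stalk}. The \emph{branches} are the components of the complement of
the root in the quotient graph.
\end{defn}

Rooted trees, graded by the number of edge orbits, generate a chain
complex $R$. The differential sums over those collapses that again give
rooted trees. The trees without a stalk span a subcomplex $Q$. Attaching
a hair at the root identifies $Q$ with the complex in
Lemma~\ref{lem:hair}(3) when that lemma applies, and with $K(G,\cF,1)$
when $n=0$. Regarding a stalk as a hair gives
\begin{equation}\label{eq:stalk}
R/Q\cong K(G,\cF,1)[1].
\end{equation}
Indeed, $R$ is the mapping cone of the quotient map $K(G,\cF,1)\to Q$,
which corresponds to collapsing the stalk. In particular, $R$ is acyclic
when $n=0$.

No collapse in $R$ lowers the number of branches. This is clear for an
edge away from the root. An edge at the root can be collapsed only if its
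other end is a different vertex with trivial stabilizer. That vertex has
valence at least three, so the branch is replaced by one or more
branches. Hence the trees with at least two branches span a subcomplex
$D\subset Q$. Put $I(G,\cF)=R/D$.

\begin{lem}[Several branches]\label{lem:branches}
The complex $D$ has a finite filtration whose quotients are direct sums
of complexes
\[
I(B_1,\cF|B_1)\otimes\cdots\otimes I(B_m,\cF|B_m),
\]
where $m\ge2$, each $B_j\ne1$, and
$\sum_j\delta(B_j,\cF|B_j)=\delta(G,\cF)$.
\end{lem}

\begin{proof}
Filter by the number $m$ of branches. The choice of root identifies $G$
with the fundamental group of the quotient graph of groups, based at the
root. The closures of the branches therefore give a decomposition
$G=B_1\ast\cdots\ast B_m$, in which each member of $\cF$ is conjugate
into exactly one $B_j$. The valence condition forces $B_j\ne1$, and
$\delta$ is additive over the $B_j$.

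The closure of the $j$th branch is the quotient of a rooted tree for
$(B_j,\cF|B_j)$ with one branch, possibly with a stalk. Conversely, given
the decomposition, any $m$ such rooted trees can be joined at their
roots. A collapse that preserves $m$ preserves the set
$\{B_1,\dots,B_m\}$, and is a collapse in one of the $m$ trees that
leaves it with one branch. So the quotient of the filtration splits over
the sets $\{B_1,\dots,B_m\}$, with the stated summands.
\end{proof}

\begin{lem}[One branch]\label{lem:onebranch}
If $(G,\cF)=(\Z,\emptyset)$, then $Q/D$ is $\Z$ in degree $1$. Otherwise
$Q/D$ has a finite filtration whose quotients are direct sums of
complexes $K(M')[b]$, where $b\ge2$ and $M'=(G',\cF',b)$ is a type with
$|\cF'|=n$ and free rank $k-b+1$.
\end{lem}

\begin{proof}
A loop at the root is a branch by itself, so it occurs in $Q/D$ only in
the first case. Otherwise, filter by the valence $b\ge2$ of the root.
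Every allowed collapse of an edge at the root increases $b$, and the
other collapses preserve it. Collapsing all edge orbits that do not meet
the root gives a splitting $S$ of $(G,\cF,1)$. Its quotient graph
consists of the root and one other vertex $v$, joined by $b$ edges. The
quotient of the filtration splits according to $S$. By
Lemma~\ref{lem:local}(1), the summand belonging to $S$ is $K(M_v)[b]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
For $G\ne1$ we prove by induction on $\delta$ that
\begin{equation}\label{eq:induction}
\low K(G,\cF,1)\ge\delta-1\qquad\text{and}\qquad\low I(G,\cF)\ge\delta .
\end{equation}
As noted above, the first inequality gives the theorem for $(G,\cF)$ and
every $s$. If $\delta=1$, then $K(G,\cF,1)$ is $\Z$ in degree $0$ and
$I(G,\cF)$ is $\Z$ in degree $1$.

Let $\delta\ge2$. Lemma~\ref{lem:branches} and the inductive hypothesis
give $\low D\ge\delta$. Next consider a complex $K(M')[b]$ from
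Lemma~\ref{lem:onebranch}. If $G'\ne1$, then
$\delta(G',\cF')=\delta-2b+2<\delta$, and by induction
\[
\low K(M')[b]\ge(\delta-2b+2)+(b-2)+b=\delta .
\]
If $G'=1$, then $n=0$ and $b=k+1$, so $\low K(M')[b]\ge2b-3=\delta-1$.
The degree for $(\Z,\emptyset)$ is also $\delta-1$. Thus
$\low(Q/D)\ge\delta-1$ always, and $\low(Q/D)\ge\delta$ if $n\ge1$.

Suppose $n=0$. Then $K(G,\cF,1)=Q$, and $\low Q\ge\delta-1$. Since $R$ is
acyclic, $\low I(G,\cF)=\low D+1>\delta$.

Suppose $n\ge1$. Then $\low Q\ge\delta$. Lemma~\ref{lem:hair}(3) gives
$\low K(G,\cF,0)\ge\delta-1$, and Lemma~\ref{lem:hair}(1) gives the same
bound for $K(G,\cF,1)$. By \eqref{eq:stalk}, $I(G,\cF)$ has the
subcomplex $Q/D$ with quotient $K(G,\cF,1)[1]$. Both have
$\low\ge\delta$, which proves \eqref{eq:induction}.
\end{proof}

\subsection{The poset of free factor systems}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $M=(G,\cF,0)$ and $\cP=\cP(G,\cF)$. Let
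$\partial\subset\cS^\circ(M)$ consist of the non-Grushko splittings. As
in \cite{BG20}, consider the order reversing map $\partial\to\cP$ given
by $T\mapsto\cF(T)$. The preimage of $\cP_{\ge\cF'}$ is
$\cS^\circ(G,\cF',0)$, which is contractible by
Proposition~\ref{prop:contractible}. Hence $\partial\simeq\cP$.

The kernel of $C(M)\to K(M)$ is the augmented chain complex of
$\partial$, raised by one degree, and $C(M)$ is acyclic. Therefore
\[
\widetilde H_j(\cP)\cong H_{j+2}(K(M)),
\]
which vanishes for $j<\delta-3$ by Theorem~\ref{thm:K}. On $\cP$ the
function $\cF'\mapsto\delta(G,\cF')$ is strictly decreasing, with values
in $\{2,\dots,\delta-1\}$. So $\dim\cP\le\delta-3$, and the first
assertion follows.

The poset $\cP(F_2,\emptyset)$ is thus a connected graph. For $k\ge3$,
the poset $\cP(F_k,\emptyset)$ is simply connected, since it is
$(k-2)$-connected \cite{BG20}. The second assertion now follows from the
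Hurewicz and Whitehead theorems.
\end{proof}

\begin{cor}\label{cor:interval}
If $\cF<\cF'$, the open interval $(\cF,\cF')$ has no reduced homology in
degrees below $\delta(G,\cF)-\delta(G,\cF')-2$.
\end{cor}

\begin{proof}
Discard the one-point factors in \eqref{eq:interval}. The proper part of
each remaining factor has no reduced homology below degree
$\bigl(\delta(A,\cF|A)-1\bigr)-2$. This is Theorem~\ref{D}, except when
$(A,\cF|A)=(\Z,\emptyset)$, where the bound is $-1$ and there is nothing
to prove. The proper part of a product of two bounded posets is homotopy
equivalent to the suspension of the join of their proper parts
\cite[1.9]{Qu78}. So the numbers $\delta(A,\cF|A)-1$ add, and
\eqref{eq:delta} completes the proof.
\end{proof}

\section{Coefficients and Stabilizers}\label{sec:coeff}

\subsection{Admissible modules}

Only one property of $\ell^2$-coefficients is needed, and isolating it
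will also give results in positive characteristic.

\begin{defn}[Admissible modules]
A $\Z\Gamma$-module $V$ is \emph{admissible} if $\gamma-1$ acts
bijectively on $V$ for every $\gamma\in\Gamma$ of infinite order. Let
$c(\Gamma)\in\{0,1,\dots,\infty\}$ be the supremum of the integers $a$
such that $H_j(\Gamma;V)=0$ for all $j<a$ and all admissible $V$.
\end{defn}

Restrictions of admissible modules to subgroups are admissible.

\begin{lem}\label{lem:basic}
The invariant $c$ has the following properties.
\begin{enumerate}
\item If $\Gamma$ has an element of infinite order, then $c(\Gamma)\ge1$.
\item If $N$ is normal in $\Gamma$, then $c(\Gamma)\ge c(N)$.
\item $c(A\times B)\ge c(A)+c(B)$.
\item If $\Gamma$ is countable, then $\bt_j(\Gamma)=0$ for $j<c(\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), $H_0(\Gamma;V)$ is a quotient of $V/(\gamma-1)V=0$. Parts (2)
and (3) follow from the Hochschild--Serre spectral sequence. For (3),
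note that $H_q(A;V)$ is an admissible $B$-module, since $\gamma-1$ is an
automorphism of the $A$-module $V$ when $\gamma\in B$ has infinite order.

For (4), $\bt_j(\Gamma)$ is the dimension of $H_j(\Gamma;\cU\Gamma)$,
where $\cU\Gamma$ is the algebra of affiliated operators
\cite[Chapter~8]{Lu02}. If $\gamma$ has infinite order, then $\gamma-1$
is injective on $\ell^2\Gamma$, and so is a unit of $\cU\Gamma$. Thus
$\cU\Gamma$ is admissible.
\end{proof}

\begin{lem}[Filtered actions]\label{lem:filtered}
Let $\Gamma$ act cellularly on a contractible complex $X$. Suppose the
chain complex of $X$ has a finite invariant filtration, each quotient of
which is a direct sum of $\Z$-free complexes $C_\lambda$ permuted by
$\Gamma$. Suppose that the stabilizer $\Gamma_\lambda$ of each summand
has a normal subgroup $N_\lambda$ that acts trivially on $C_\lambda$ and
satisfies
\[
\low(C_\lambda)+c(N_\lambda)\ge a .
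\]
Then $c(\Gamma)\ge a$.
\end{lem}

\begin{proof}
Let $V$ be admissible. Then $H_*(\Gamma;V)$ is the hyperhomology
$H_*(\Gamma;C_*(X)\otimes V)$; see \cite[VII.5--7]{Br94}. By the
filtration and Shapiro's lemma, it suffices to show that
$H_j(\Gamma_\lambda;C_\lambda\otimes V)=0$ for $j<a$. By the
Hochschild--Serre spectral sequence, it suffices to do so with
$N_\lambda$ in place of $\Gamma_\lambda$. Let $P$ be a free resolution of
$\Z$ over $N_\lambda$. As $N_\lambda$ acts trivially on $C_\lambda$, the
group in question is the homology of
$C_\lambda\otimes(P\otimes_{N_\lambda}V)$. By the K\"unneth theorem, this
vanishes below degree $\low(C_\lambda)+c(N_\lambda)$.
\end{proof}

\subsection{One factor with an element of infinite order}

\begin{prop}\label{prop:infinite}
Let $(G,\cF,s)$ be a type, and suppose that some member $A$ of $\cF$ has
an element of infinite order. Put $z=0$ if $A$ has trivial center, and
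$z=1$ otherwise. Then
\[
c(\Gamma(G,\cF,s))\ge\delta(G,\cF)+s-1-z .
\]
\end{prop}

\begin{proof}
We induct on $\delta=\delta(G,\cF)$, treating all $s$ at once. Write
$\Gamma=\Gamma(G,\cF,s)$. If $\delta=1$, then $G=A$, and there is nothing
to prove for $s=0$. For $s\ge1$ the group $\Gamma$ has $A^{s-1}$ as a
normal subgroup, and by \eqref{eq:tuples} it is isomorphic to $A^s$ when
$z=0$. Lemma~\ref{lem:basic} gives the bound.

Now let $\delta\ge2$. Then $G$ is a non-trivial free product, so it has
trivial center. The group $\Gamma$ acts, through $\Out(G,\cF)$, on the
contractible simplicial complex with face poset $\cS^\circ(G,\cF,0)$.

\smallskip\emph{Step 1: the filtration.}
Each splitting $T$ has a unique vertex $w$ fixed by $A$. Collapsing an
edge orbit that meets $w$ increases $\mu(M_w)$, and the other collapses
leave $M_w$ unchanged. Filter the chain complex by $\mu(M_w)$.

Let $S$ be obtained from $T$ by collapsing all edge orbits that do not
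meet $w$. It is a non-trivial splitting, and every edge of
$G\backslash S$ meets $w$. The quotients of the filtration split
according to $S$. By Lemma~\ref{lem:local}(1), the summand belonging to
$S$ is
\[
C_S=\Bigl(\bigotimes_{v\ne w}C(M_v)\Bigr)[e-1],\qquad e=e(S).
\]
Let $N_S\le\Gamma$ be the preimage of the factor
$\Gamma(M_w)\le\Out(G,\cF)$ from Lemma~\ref{lem:local}(2). The stabilizer
of $S$ fixes the vertex $w$ of $G\backslash S$, so it normalizes $N_S$.
Also, $N_S$ acts trivially on $C_S$. We shall check the inequality in
Lemma~\ref{lem:filtered}.

The complex $C_S$ is acyclic unless each $G_v$ with $v\ne w$ is trivial
or is a member of $\cF$. So suppose that $G\backslash S$ has $p$ vertices
$v\ne w$ of the first kind, $q$ of the second kind, and no others. Let it
have $\ell$ loops. Put $b=s_w$ and $\delta_w=\delta(G_w,\cF|G_w)$. Then
\begin{equation}\label{eq:count}
b=e+\ell,\qquad\sum_{v\ne w}s_v=e-\ell,\qquad
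\delta-\delta_w=2(e-p-q)+q .
\end{equation}
Here $e-p-q\ge0$ is the first Betti number of $G\backslash S$. Since
$e\ge1$ and $e\ge3p$, we have $e-p\ge1$. It follows that
$\delta_w<\delta$. By Theorem~\ref{thm:K}, a vertex of the first kind has
$\low C(M_v)\ge s_v-3$, and one of the second kind has
$\low C(M_v)\ge s_v-1$. Hence
\begin{equation}\label{eq:CS}
\low(C_S)\ge(e-1)+(e-\ell)-3p-q .
\end{equation}

\smallskip\emph{Step 2: the group $N_S$.} We claim that
\begin{equation}\label{eq:NS}
c(N_S)\ge\delta_w+b+s-1-z .
\end{equation}
For $s=0$ this is the inductive hypothesis, so let $s\ge1$. Write
elements of $N_S$ as tuples $(\varphi_1,\dots,\varphi_s)$, as in
\eqref{eq:tuples}. Each $\varphi_i$ induces an automorphism of the tree
$S$, so $N_S$ acts on the contractible complex $S^s$.

Let $W$ be the $G$-orbit of $w$. Divide $S$ into \emph{pieces}: the
points of $W$ and the components of $S\setminus W$. Each such component
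$U$ is an open edge or the open star of a vertex outside $W$, and
$\low C_*(\overline U,\overline U\cap W)\ge1$. Filter the chain complex
of $S^s$ by the number of coordinates outside $W$. The quotients split
according to $s$-tuples of pieces. If $t$ of the pieces in a tuple are
points of $W$, the corresponding summand has $\low\ge s-t$.

Fix such a tuple, numbered so that the first $t$ pieces are points
$x_1,\dots,x_t$ of $W$. Let $N'$ be the subgroup of $N_S$ in which each
$\varphi_i$ fixes the $i$th piece pointwise. It is normal in the
stabilizer of the tuple and acts trivially on the summand.

Let $i>t$. Since $G$ acts freely on edges, each class in
$\Gamma(M_w)\le\Out(G,\cF)$ has exactly one representative fixing a
chosen edge of the $i$th piece. This representative fixes the whole
piece, because the class has trivial component at every vertex
$v\ne w$. So the coordinates $\varphi_i$ with $i>t$ are determined by the
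outer class and impose no condition on it. Forgetting them identifies
$N'$ with the factor at $w$ in the stabilizer of the splitting $S$ with
hairs attached at $x_1,\dots,x_t$. By Lemma~\ref{lem:local}(2),
\[
N'\cong\Gamma(G_w,\cF|G_w,b+t).
\]
The inductive hypothesis gives $c(N')\ge\delta_w+b+t-1-z$. Adding $s-t$
and applying Lemma~\ref{lem:filtered} proves \eqref{eq:NS}.

\smallskip\emph{Step 3: the count.} Combining \eqref{eq:count},
\eqref{eq:CS} and \eqref{eq:NS} gives
\[
\low(C_S)+c(N_S)\ge(\delta+s-1-z)+(e-p-1)\ge\delta+s-1-z .
\]
Lemma~\ref{lem:filtered} completes the induction.
\end{proof}

\section{Proofs and Examples}\label{sec:proofs}

We return to the assumption $n+k\ge2$. The factors $G_i$ may all be
finite, or there may be none, so Proposition~\ref{prop:infinite} need not
apply to $\cF$. It does apply to every larger free factor system, and
Corollary~\ref{cor:interval} lets us exploit this.

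\begin{thm}\label{thm:main}
Let $d$ be as in Theorem~\ref{A}. Then $c(\Gamma(G,\cF,s))\ge d+s$ for
every $s\ge0$.
\end{thm}

\begin{proof}
The group $\Gamma(G,\cF,s)$ acts on the poset of all free factor systems
$\cF'>\cF$. This poset is contractible, since it has the maximum
$\{[G]\}$. Filter its simplicial chain complex by the value of
$\delta'=\delta(G,\cF')$ at the largest element $\cF'$ of a chain. The
quotients split according to $\cF'$. The summand $C_{\cF'}$ is the
augmented chain complex of the open interval $(\cF,\cF')$, raised by one
degree. With $\delta=\delta(G,\cF)$, Corollary~\ref{cor:interval} gives
\[
\low(C_{\cF'})\ge\delta-\delta'-1 .
\]

The subgroup $N_{\cF'}=\Gamma(G,\cF',s)$ is normal in the stabilizer of
$\cF'$. It fixes every free factor system below $\cF'$, so it acts
trivially on $C_{\cF'}$. Since $\cF'>\cF$, some member $A$ of $\cF'$ has
$\delta(A,\cF|A)\ge2$. Either $A$ is a non-trivial free product, or
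$(A,\cF|A)=(\Z,\emptyset)$, which is possible only if $k\ge1$. In both
cases $A$ has an element of infinite order, and in the first it has
trivial center. By Proposition~\ref{prop:infinite},
\[
\low(C_{\cF'})+c(N_{\cF'})\ge(\delta-\delta'-1)+(\delta'+s-1-z)
=2k+n-2-z+s,
\]
where $z\le1$, and $z=0$ if $k=0$. The right side is at least $d+s$, and
Lemma~\ref{lem:filtered} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $s=0$ and $s=1$ in Theorem~\ref{thm:main} and use
Lemma~\ref{lem:basic}(4). For a Grushko decomposition, $\Aut(G)$ permutes
the members of $\cF$. So $\Aut(G,\cF)$ and $\Out(G,\cF)$ are normal in
$\Aut(G)$ and $\Out(G)$, and Lemma~\ref{lem:basic}(2) gives the last
assertion.
\end{proof}

Each group $\Gamma$ in Theorems~\ref{B} and \ref{C} has a finite index
subgroup with a finite classifying space. Its $\ell^2$-Betti numbers
therefore vanish above its virtual cohomological dimension, and their
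alternating sum is $\chi(\Gamma)$ \cite[Theorem~1.35]{Lu02}.

\begin{proof}[Proof of Theorem~\ref{C}]
The virtual cohomological dimensions of $\Out(F_k)$ and $\Aut(F_k)$ are
$2k-3$ and $2k-2$ \cite{CV86,Ha95}. Theorem~\ref{A} with $n=0$ gives
vanishing in all lower degrees. Finally,
$\chi(\Aut(F_k))=\chi(F_k)\,\chi(\Out(F_k))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The virtual cohomological dimensions of $\Out(G)$ and $\Aut(G)$ are $n-2$
and $n-1$ \cite{KV93,MM96}. Moreover \cite{MM96},
\begin{gather*}
[\Wh(G):\FR(G)]=\prod_i|\Inn(G_i)|,\\
[\Aut(G):\Wh(G)]=[\Out(G):\OWh(G)]=|\Omega|\prod_i|\Out(G_i)| .
\end{gather*}
Since $\ell^2$-Betti numbers scale with the index, Theorem~\ref{A} shows
that each of the five groups can have a non-zero $\ell^2$-Betti number
only in the stated degree. As $\chi(\Wh(G))=\chi(G)\,\chi(\OWh(G))$, it
remains to find $\chi(\OWh(G))$.

For this we use two results of \cite{JMM07}. Let $\tau$ range over the
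hypertrees on $\{1,\dots,n\}$, and let $\val(i)$ be the number of
hyperedges containing $i$. Put
$\omega(\tau)=\prod_E(|E|-1)^{|E|-2}$, the product being over the
hyperedges. Lemma~5.1 and Theorem~3.11 of that paper state that
\begin{gather}
\chi(\OWh(G))=(-1)^n\sum_\tau\omega(\tau)\,\chi(\Stab\tau)
\prod_i(-1)^{\val(i)-1},\label{eq:JMM1}\\
\sum_\tau\omega(\tau)\prod_ix_i^{\val(i)-1}=(x_1+\cdots+x_n+n-1)^{n-2}.
\label{eq:JMM2}
\end{gather}
Here $\Stab\tau$ is the stabilizer of the vertex $\tau$ of the
McCullough--Miller complex. This vertex is a Grushko splitting in whose
quotient graph the vertex with group $G_i$ has valence $\val(i)$. The
quotient graph is a tree with labelled leaves, so the stabilizer acts
trivially on it, and Lemma~\ref{lem:local}(2) gives
\begin{equation}\label{eq:stab}
\Stab\tau\cong\prod_i\bigl(G_i^{\val(i)-1}\rtimes\Inn(G_i)\bigr).
\end{equation}
Substituting $x_i=-|G_i|^{-1}$ in \eqref{eq:JMM2} now yields
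\[
\chi(\OWh(G))=(-1)^n\beta^{n-2}\prod_i|\Inn(G_i)|^{-1}.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:correction}
The stabilizers quoted in \cite{JMM07} omit the factors $\Inn(G_i)$ of
\eqref{eq:stab}, which leads to the formula
$\chi(\OWh(G))=\chi(G)^{n-2}$ stated there. The omission is harmless for
abelian factors. Its effect is visible for $n=2$, where
$\OWh(G)=\Inn(G_1)\times\Inn(G_2)$. The derivations of \eqref{eq:JMM1}
and \eqref{eq:JMM2} are unaffected. Compare Griffin's discussion of
\cite{JMM07} in \cite{Gr13}.
\end{rem}

\begin{exmp}[Factors of order two]
For $n\ge3$, the only non-zero $\ell^2$-Betti number of $\Out(W_n)$ is
\[
\bt_{n-2}(\Out(W_n))=\frac{(n-2)^{n-2}}{2^{n-2}\,n!}.
\]
For $n=3$ this is $1/12$, as it should be for
$\Out(W_3)\cong\mathrm{PGL}_2(\Z)$. By \cite[\S6]{JMM07}, the palindromic
automorphism group $\Pi A(F_n)$ has a subgroup of index $n!$ that maps
onto $\OWh(W_{n+1})$ with kernel of order two. So for $n\ge2$ its only
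non-zero $\ell^2$-Betti number is $\bt_{n-1}=(n-1)^{n-1}/(2^n\,n!)$.
\end{exmp}

\begin{exmp}[Amenable factors]
The assertion about $\OWh(G)$ in Theorem~\ref{B} holds for all
non-trivial finitely generated amenable $G_i$, if we read $1/\infty$ as
$0$ in the formulas for $\beta$ and $\bt_{n-2}$. Indeed, the stabilizers
\eqref{eq:stab} are then amenable. So the $\ell^2$-Betti numbers can be
computed on the McCullough--Miller complex, which has dimension $n-2$,
and their alternating sum is \eqref{eq:JMM1} with $|\Stab\tau|^{-1}$ in
place of $\chi(\Stab\tau)$ \cite[Theorems~6.54 and 6.80]{Lu02}. Taking
$G_i=\Z$ recovers the value $(n-1)^{n-2}$ of \cite{MM04}. We do not
compute the $\ell^2$-Betti numbers in degrees $\ge n-2$ for non-amenable
factors.
\end{exmp}

\begin{exmp}[Finite factors and a free factor]
Let the $G_i$ be finite, with $n,k\ge1$. A Grushko splitting has between
$k+n-1$ and $3k+2n-3$ edge orbits. So $\Out(G)$ acts with finite
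stabilizers on a contractible complex of dimension at most $2k+n-2$. By
Theorem~\ref{A}, its $\ell^2$-Betti numbers vanish outside the two
degrees $2k+n-3$ and $2k+n-2$.

Both degrees can occur. Let $G=G_1\ast G_2\ast\Z$ with $|G_1|\ge3$, and
let $X$ be the poset of splittings whose quotient graph is a circle.
Collapsing all edges off the circle defines a map $\cO(G,\cF,0)\to X$.
The preimage of $X_{\ge S}$ is $\prod_v\cO(M_v)$, so $X$ is contractible.
The circles have one or two edges, so $X$ is a subdivided tree. By
Lemma~\ref{lem:local}(2), its edge stabilizers are finite and its vertex
stabilizers are virtually $(G_1\ast G_2)^2$. The Mayer--Vietoris sequence
shows that $\bt_1(\Out(G))$ and $\bt_2(\Out(G))$ are both positive. In
particular, the bound $d=n-2$ for $k=0$ does not extend to $2k+n-2$ for
$k\ge1$.
\end{exmp}

\section{Homology growth}\label{sec:growth}

Theorem~\ref{thm:main} concerns all admissible modules, so it also
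controls homology in positive characteristic. For $\Out(W_n)$ in degrees
at most $\lfloor n/2\rfloor-1$, the following result is in \cite{GGH22}.
That paper also bounds torsion growth in those degrees, which we do not
address.

\begin{cor}
Let $\Gamma$ be one of the groups in Theorem~\ref{B} or \ref{C}. Let
$\Gamma_1\ge\Gamma_2\ge\cdots$ be torsion-free normal subgroups of finite
index with trivial intersection. Then for every field $\mathbb K$ and
every $j$,
\[
\lim_{i\to\infty}\frac{\dim_{\mathbb K}H_j(\Gamma_i;\mathbb K)}
{[\Gamma:\Gamma_i]}=\bt_j(\Gamma).
\]
\end{cor}

\begin{proof}
Passing to a finite index subgroup that is a term of the sequence, and
using Lemma~\ref{lem:basic}(2), we see that the case of $\FR(G)$ follows
from that of $\Wh(G)$ once the $\Gamma_i$ are replaced by their cores;
we give instead a direct argument that covers all cases. Let $a$ be the
virtual cohomological dimension of $\Gamma$. For the groups other than
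$\FR(G)$, Theorem~\ref{thm:main} and Lemma~\ref{lem:basic}(2) give
$c(\Gamma)\ge a$. The same bound holds for $\FR(G)$, by Shapiro's lemma.
Indeed, $\FR(G)$ is normal of finite index $m$ in $\Wh(G)$, and a module
induced from an admissible one is admissible: $\gamma^m-1$ acts
bijectively on each coset summand, and hence $\gamma-1$ acts bijectively.

Put $V_i=\mathbb K[\Gamma/\Gamma_i]$. Let $V$ be the quotient of the ring
$\prod_i\End_{\mathbb K}(V_i)$ by the ideal of sequences of rank
$o(\dim V_i)$, with $\Gamma$ acting by left multiplication. If $\gamma$
has infinite order, its order $m_i$ in $\Gamma/\Gamma_i$ tends to
infinity, and the kernel of $\gamma-1$ on $V_i$ has dimension
$\dim V_i/m_i$. So $\gamma-1$ is a unit of $V$, and $V$ is admissible.
Thus $H_j(\Gamma;V)=0$ for $j<a$.

Take a free resolution of $\Z$ over $\Z\Gamma$ with finite ranks $r_j$.
It gives complexes $(V_i^{r_j},\partial_j)$ that compute
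$H_*(\Gamma_i;\mathbb K)$, and a complex $(V^{r_j},\partial_j)$ that
computes $H_*(\Gamma;V)$. Fix $j<a$, and let $\pi_i$ be a linear
projection of $V_i^{r_j}$ onto $\ker\partial_j$. The $r_j$ block columns
of $(\pi_i)_i$ are cycles in $V^{r_j}$, and hence are boundaries. So
there are linear maps $\rho_i$ for which $\pi_i-\partial_{j+1}\rho_i$ has
rank $o(\dim V_i)$. Therefore
\[
\dim_{\mathbb K}H_j(\Gamma_i;\mathbb K)
=\operatorname{rank}\pi_i-\operatorname{rank}\partial_{j+1}=o(\dim V_i).
\]
This proves the assertion for $j<a$. For $j>a$ the homology vanishes.
The case $j=a$ then follows from
$\chi(\Gamma_i)=[\Gamma:\Gamma_i]\,\chi(\Gamma)$.
\end{proof}

\end{document}
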